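\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}

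\begin{document}

\title{Finitely generated simple groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed connected manifold of positive dimension carries a
minimal action of an infinite, finitely generated simple group. On a smooth
manifold the action can be taken smooth, and in dimension at least two it can
be taken to preserve any given volume form or symplectic form. More precisely,
every finite subset of a classical simple group of diffeomorphisms lies in a
dense, finitely generated simple subgroup. In particular, the theorems of
Malcev and Selberg on linear groups both fail for area-preserving
diffeomorphisms of the sphere.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By a theorem of Malcev, finitely generated linear groups are residually finite,
so none of them is both infinite and simple. One of the themes of the Zimmer
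program is to ask which theorems on linear groups remain true for groups of
diffeomorphisms of a closed manifold, above all for those preserving a volume
form; see the survey \cite{F11}. An invariant volume is known to restrict such
groups severely, see \cite{P02}, \cite{FH06}, \cite{HKR20}. For example, Fisher
and Silberman \cite{FS08} showed that a finitely generated group with no
non-trivial finite quotient has no non-trivial smooth volume-preserving action,
provided it also satisfies a strong fixed point property.

This leaves a basic question: can an infinite, finitely generated simple group
act non-trivially by volume-preserving diffeomorphisms of a closed manifold,
and if so, on which manifolds? We show that it can, on every closed oriented
manifold of dimension at least two. Our main result, Theorem \ref{maintheorem},
says more. Let $M$ be closed and connected, and let $\cG$ be the identity
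component of its group of homeomorphisms, diffeomorphisms or contactomorphisms,
or its group of Hamiltonian or exact volume-preserving diffeomorphisms. Then
\emph{every finite subset of $\cG$ is contained in a finitely generated simple
subgroup which is dense in $\cG$.}

The closest earlier results come from dimensions one and zero. Ghys and
Sergiescu \cite{GS87} realized Thompson's simple group $T$ by $C^\infty$
diffeomorphisms of the circle. Hyde and Lodha \cite{HL19} and Matte Bon and
Triestino \cite{MT20} constructed finitely generated simple groups acting on
the line. Hyde, Lodha and Rivas \cite{HLR23} gave such groups which also act
minimally by homeomorphisms on the circle or on the torus. On the Cantor set,
Matui \cite{M06} obtained finitely generated simple groups with an invariant
probability measure, as commutator subgroups of topological full groups. We
know of no earlier example of an infinite, finitely generated simple group of
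volume-preserving diffeomorphisms of a closed manifold.

In \S\ref{motivationsection} we explain informally why an invariant volume
gets in the way of the usual proofs of simplicity. In \S\ref{reviewsection} we
recall the groups $\cG$ and the facts we need about them.

The group theory is in \S\ref{smallsection}. Theorem \ref{criterion} states
that a dense subgroup of $\cG$ generated by finitely many elements of
sufficiently small support has a commutator subgroup which is both finitely
generated and simple. The proof combines two well-known tools, the invariant of
Bieri, Neumann and Strebel \cite{BNS87} and Higman's double commutator argument
\cite{H54}. In \S\ref{densesection} we construct finitely generated dense
subgroups and deduce the main theorem.

Finally, \S\ref{examplessection} gives the consequences: minimal and ergodic
actions, the failure of the theorems of Malcev and Selberg, and continuum many
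isomorphism types on each smooth manifold.

\medskip

Throughout, manifolds are connected and of positive dimension, and smooth means
$C^\infty$. We write $[a,b]=aba^{-1}b^{-1}$, and $G'$ for the commutator
subgroup of a group $G$. The support of a homeomorphism is the closure of the
set of points it moves. We say that $h$ \emph{displaces} a set $A$ if
$hA\cap A=\emptyset$.

\section{Simplicity in the presence of an invariant volume}
\label{motivationsection}

This section is not used in the proofs. Let $G$ be a group of homeomorphisms
and $N\ne 1$ a normal subgroup. Higman observed that if an element of $N$
displaces a set $A$, then $N$ contains the commutator of any two elements of
$G$ supported in $A$. A given non-trivial element of $N$ displaces some tiny
ball. The usual next step, as in \cite{E70} or \cite{KKL19}, is to shrink the
supports of the generators into this ball by conjugation.

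If $G$ preserves a volume form, this step is impossible. One can instead try to
factor each generator into pieces of arbitrarily small support, as one does in
the full group of volume-preserving diffeomorphisms. But this asks for exact
identities at every scale, and it is not clear how to obtain these from finitely
many smooth generators.

We enlarge the displaced set instead. If $G$ is dense in a simple group $\cG$,
then the closure of $N$ is normal in $\cG$, so $N$ is itself dense. Displacing a
compact set is an open condition. Thus $N$ displaces every compact set that
$\cG$ does, and we can work at one fixed scale, depending only on $\cG$.

This leads to the simplicity of $G'$, but a commutator subgroup need not be
finitely generated. Here small supports help a second time. Each generator has
conjugates supported in different parts of the manifold. These commute with one
another and have the same image in $G/G'$, and this forces $G'$ to be finitely
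generated.

\section{Review of the classical transformation groups}
\label{reviewsection}

We follow \cite{B97}. Let $M$ be a closed manifold of dimension $n$.

\begin{definition}
\label{classicaldef}
If $M$ is smooth, we consider the following Lie algebras $\fg$ of smooth vector
fields on $M$.
\begin{itemize}
\item[(W)] All vector fields.
\item[(S)] Given a volume form $\Omega$, with $n\ge2$, the fields $X$ with
$\iota_X\Omega$ exact.
\item[(H)] Given a symplectic form $\omega$, the fields $X$ with
$\iota_X\omega$ exact.
\item[(K)] Given a contact form $\alpha$, with $n\ge3$, the fields whose flow
preserves $\ker\alpha$.
\end{itemize}
In each case $\cG$ is the group of time-one maps of smooth time-dependent
vector fields with values in $\fg$, with the $C^\infty$ topology. Thus $\cG$ is
$\Diff_0(M)$ in case (W) and $\Ham(M,\omega)$ in case (H). We also allow
\begin{itemize}
\item[(T)] $M$ is a topological manifold, and $\cG=\Homeo_0(M)$ is the group of
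homeomorphisms isotopic to the identity, with the uniform topology.
\end{itemize}
We call these five the \emph{classical groups}.
\end{definition}

In the smooth cases $\fg$ is closed in the space of all vector fields and is
invariant under $\cG$. For $n=2$, cases (S) and (H) coincide.

\begin{theorem}
\label{classicaltheorem}
Let $\cG$ be a classical group.
\begin{enumerate}
\item $\cG$ is simple.
\item For any open cover of $M$, the group $\cG$ is generated by its elements
which are supported in a member of the cover.
\end{enumerate}
\end{theorem}

Cases (W) and (S) are due to Thurston, building on work of Epstein, Herman and
Mather, see \cite{T74a} and \cite{B97}, Chapters 2 and 5. Case (H) is due to
Banyaga \cite{B78} and case (K) to Rybicki \cite{R10}. Case (T) follows from
\cite{A58}, \cite{F60} and \cite{EK71}.

For the rest of this section we are in one of the smooth cases. Every point of
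$M$ is the center of arbitrarily small \emph{standard charts}. By this we mean
an open set $U$, identified with an open ball about the origin of $\RR^n$, on
which the given form, if there is one, is respectively
\[
dx_1\wedge\cdots\wedge dx_n,\qquad \sum dp_i\wedge dq_i,\qquad
dz+\sum(p_i\,dq_i-q_i\,dp_i).
\]
A \emph{standard ball} $B\subset U$ is a strictly smaller concentric open ball.
Write $\fp$ for the Lie algebra of polynomial vector fields on $\RR^n$ which
are respectively arbitrary, divergence free, Hamiltonian or contact.

\begin{lemma}
\label{locallemma}
Let $B\subset U$ be a standard ball in a standard chart.
\begin{enumerate}
\item For any open cover of $M$, each element of $\fg$ is a finite sum of
elements of $\fg$ supported in members of the cover.
\item Each element of $\fp$ agrees on $B$ with an element of $\fg$ supported in
$U$.
\item The restriction to $B$ of an element of $\fg$ is a $C^\infty$ limit of
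elements of $\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\fg$ are exactly the fields obtained by applying a fixed linear
differential operator to a \emph{potential}. The potential is the field itself
in case (W), an $(n-2)$-form in case (S), and a function in cases (H) and (K).
In a standard chart, $\fp$ consists of the fields which have a polynomial
potential. For (1), multiply a potential by a partition of unity. For (2),
multiply it by a cut-off function. For (3), approximate it on the closure of $B$
by polynomials.
\end{proof}

The next lemma is classical. We include a proof for completeness.

\begin{lemma}
\label{polynomiallemma}
The Lie algebra $\fp$ is finitely generated.
\end{lemma}

\begin{proof}
(S) The divergence free fields with homogeneous coefficients of degree $k$ form
an irreducible module under the linear ones, $\mathfrak{sl}_n$. Since
\[
[x_1^2\partial_1-2x_1x_2\partial_2,\;x_1^k\partial_2]=(k+2)x_1^{k+1}\partial_2,
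\]
induction shows that the fields of degree at most $2$ generate.

(W) We have $[x_1^2\partial_1,x_1^k\partial_1]=(k-2)x_1^{k+1}\partial_1$. So the
algebra generated by the fields of degree at most $3$ contains every
$x_1^k\partial_1$, which settles the case $n=1$. If $n\ge2$ it also contains the
divergence free fields. Modulo these, the fields of degree $k\ge1$ form the
irreducible $\mathfrak{sl}_n$-module of forms of degree $k-1$, in which
$x_1^k\partial_1$ is non-zero.

(H) We show that the polynomials in $p,q$ are generated under the Poisson
bracket by those of degree at most $3$. The forms of degree $k$ are an
irreducible module under the quadratic forms, and
$\{p_1^2q_1,p_1^k\}=\pm kp_1^{k+1}$. So this again follows by induction.

(K) Identify a contact field $X$ with the function $\alpha(X)$. Put
$D=1-\frac12\sum(p_i\partial_{p_i}+q_i\partial_{q_i})$. The Lie bracket becomes
\[
[f,g]=(Df)\,\partial_zg-(Dg)\,\partial_zf
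+\tfrac12\sum(\partial_{p_i}f\,\partial_{q_i}g-\partial_{q_i}f\,\partial_{p_i}g).
\]
Consider the algebra generated by the polynomials of degree at most $3$. By (H)
it contains all polynomials in $p,q$. It contains all powers of $z$, as
$[z^2,z^k]=(k-2)z^{k+1}$. For a form $g(p,q)$ of degree $d$ we have
\[
[z^{k+1},g]=(k+1)(d/2-1)z^kg,
\]
so it contains $z^kg$ if $d\ne2$. Finally, for $d=3$ and $k\ge1$,
\[
2[z^kp_1,g]=kz^{k-1}p_1g+z^k\partial_{q_1}g.
\]
The first term on the right is already in the algebra, and $\partial_{q_1}g$ is
an arbitrary quadratic form.
\end{proof}

\begin{remark}
\label{basicremark}
By Lemma \ref{locallemma}, (2), there are elements of $\fg$ with arbitrarily
small support and any prescribed value at a given point, and every non-empty
open set supports two elements of $\fg$ which do not commute. Taking flows, we
see that $\cG$ is transitive on $M$, that every finite subset of $M$ is
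displaced by an element of $\cG$, and that every non-empty open set supports two
elements of $\cG$ which do not commute. These three statements hold in case (T)
as well, using flows inside charts.
\end{remark}

\section{Groups generated by elements of small support}
\label{smallsection}

\subsection{Finite generation of the commutator subgroup.}

We use the following form of \cite{BNS87}, Theorem B1. See \cite{S12} for the
formulation in terms of Cayley graphs.

\begin{theorem}[Bieri--Neumann--Strebel]
\label{BNStheorem}
Let $G$ be a group with a finite generating set $R$, and let $\mathcal C$ be its
Cayley graph, with edges joining $g$ to $gr$ for $r\in R$. Suppose that for each
non-zero homomorphism $\chi:G\to\RR$, the subgraph of $\mathcal C$ spanned by
$\{g\,|\,\chi(g)\ge0\}$ is connected. Then $G'$ is finitely generated.
\end{theorem}

The use of commuting elements to verify the hypothesis is standard, see
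\cite{MV95} and \cite{KMM15}. The case we need is the following.

\begin{lemma}
\label{fglemma}
Let $G$ be generated by a finite set $S$. Suppose that for all $s,t\in S$ there
is a conjugate $c(s,t)$ of $s$ in $G$ which commutes with both $s$ and $t$. Then
$G'$ is finitely generated.
\end{lemma}

\begin{proof}
Let $R$ consist of $S$ and the elements $c(s,t)$. Given $\chi\ne0$, choose
$s\in S$ with $\chi(s)\ne0$. We treat the case $\chi(s)>0$. In the other case
one uses negative powers of $s$ and $c(s,t)$ below.

Let $\chi(g)\ge0$, and choose a path $1=g_0,g_1,\ldots,g_l=g$ using only
generators from $S$. Choose $k\ge0$ with $\chi(g_i)+k\chi(s)\ge0$ for all $i$.
Within $\{\chi\ge0\}$ we can join $1$ to $s^k$ and $g$ to $gs^k$. It remains to
join $hs^k$ to $hts^k$ whenever $\{h,ht\}$ is an edge of the path, with $t\in S$.
Put $c=c(s,t)$, so that $\chi(c)=\chi(s)$, and pass in turn through
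\[
hs^k,\quad hs^kc^k=hc^ks^k,\quad hc^k,\quad hc^kt=htc^k,\quad
htc^ks^k=hts^kc^k,\quad hts^k.
\]
Each step is right multiplication by a power of a single element of $R$, so
$\chi$ is monotone along it. All six vertices displayed have $\chi\ge0$. Thus
Theorem \ref{BNStheorem} applies.
\end{proof}

\subsection{Simplicity of the commutator subgroup.}

The following is Higman's argument \cite{H54}, in a form which applies to normal
subgroups of $G'$.

\begin{lemma}
\label{higmanlemma}
Let $G$ be a group of homeomorphisms and $N$ a normal subgroup of $G'$. Let
$a,b\in G$ be supported in a set $A$. Suppose there are $h_1,h_2\in G$ and
$h_3\in N$ such that
\begin{equation}
\label{smalleq}
A,\ h_1A,\ h_2A\ \text{are pairwise disjoint, and $h_3$ displaces their union.}
\end{equation}
Then $[a,b]\in N$.
\end{lemma}

\begin{proof}
The elements
\[
\tilde a=a\cdot h_1a^{-1}h_1^{-1},\qquad \tilde b=b\cdot h_2b^{-1}h_2^{-1}
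\]
lie in $G'$ and are supported in $A\cup h_1A\cup h_2A$. Since these three sets
are disjoint, $[\tilde a,\tilde b]=[a,b]$. Now
$[\tilde a,h_3]=\tilde a\cdot h_3\tilde a^{-1}h_3^{-1}$ lies in $N$, and its
second factor commutes with $\tilde a$ and $\tilde b$. Hence
$[\tilde a,\tilde b]=[[\tilde a,h_3],\tilde b]\in N$.
\end{proof}

We can now put the two lemmas together.

\begin{theorem}
\label{criterion}
Let $\cG$ be a non-abelian group of homeomorphisms of a compact metric space
$M$, with the uniform topology. Suppose that $\cG$ has no closed normal
subgroups other than $1$ and $\cG$, and that every finite subset of $M$ is
displaced by some element of $\cG$. Then there is a $\delta>0$ with the
following property. If a dense subgroup $G\subseteq\cG$ is generated by finitely
many elements whose supports have diameter less than $\delta$, then $G'$ is
finitely generated, simple and dense.
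\end{theorem}

\begin{proof}
Call a compact set $A$ \emph{small} if \eqref{smalleq} holds for some
$h_1,h_2,h_3\in\cG$. The image of a small set under an element of $\cG$ is
small. For fixed $A$, condition \eqref{smalleq} is open in $(h_1,h_2,h_3)$.

Every point $x$ has a small neighborhood. Indeed, choose $h_1$ displacing
$\{x\}$, then $h_2$ displacing $\{x,h_1x\}$, and then $h_3$ displacing
$\{x,h_1x,h_2x\}$. These work for any sufficiently small closed ball about $x$.
So $M$ is covered by the interiors of finitely many small sets $A_j$, with
associated elements $h_{1,j},h_{2,j},h_{3,j}$. Choose $\delta>0$ so that
\begin{enumerate}
\item every set of diameter less than $2\delta$ lies in some $A_j$;
\item for each $j$, the distance from $h_{1,j}A_j$ to $h_{2,j}A_j$ is greater
than $\delta$.
\end{enumerate}
Let $G$ be as in the statement, and let $S$ be the given generating set.

We first check that $G'$ is finitely generated. Let $s,t\in S$, and choose $j$
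with $\supp s\subseteq A_j$. By (2), one of the sets $h_{1,j}A_j$ and
$h_{2,j}A_j$ is disjoint from $\supp t$, and both are disjoint from $A_j$. Thus
some $h\in\cG$ satisfies
\[
h(\supp s)\cap(\supp s\cup\supp t)=\emptyset.
\]
This is an open condition, so we may take $h\in G$. Then $hsh^{-1}$ commutes
with $s$ and $t$, and Lemma \ref{fglemma} applies.

Next, a non-trivial subgroup of $\cG$ which is normalized by a dense subgroup is
itself dense, because its closure is normal in $\cG$. As $\cG$ is not abelian,
neither is $G$. So $G'$ is non-trivial, and hence dense. In turn, any
non-trivial normal subgroup $N$ of $G'$ is dense.

It remains to show $N=G'$. The group $G'$ is generated by the elements
$[gsg^{-1},gtg^{-1}]$ with $g\in G$ and $s,t\in S$. If $\supp s$ and $\supp t$
are disjoint, this commutator is trivial. Otherwise their union has diameter
less than $2\delta$, so by (1) it lies in some $A_j$. Then $gsg^{-1}$ and
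$gtg^{-1}$ are supported in the small set $A=gA_j$. Since $G$ and $N$ are dense,
we can satisfy \eqref{smalleq} with $h_1,h_2\in G$ and $h_3\in N$. By Lemma
\ref{higmanlemma} the commutator lies in $N$.
\end{proof}

\section{Dense subgroups and the main theorem}
\label{densesection}

To apply Theorem \ref{criterion} we need a finitely generated dense subgroup. We
begin with the smooth cases. Approximation by the flows of finitely many vector
fields which generate a dense Lie algebra is familiar from control theory, see
\cite{CLT20} and \cite{AS22}. To pass from charts to $M$ we use an infinitesimal
version of the double commutator argument, in the spirit of \cite{SP54}.

\begin{lemma}
\label{trotterlemma}
Let $K$ be a closed subgroup of a smooth classical group $\cG$. Then
\[
\fk:=\{X\in\fg\,|\,\exp(tX)\in K\text{ for all }t\in\RR\}
\]
is a closed Lie subalgebra of $\fg$.
\end{lemma}

\begin{proof}
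A flow depends continuously on its vector field in the $C^\infty$ topology, so
$\fk$ is closed. It is clearly stable under scalar multiplication and under the
action of $K$. It is stable under addition by the product formula
\[
\exp(t(X+Y))=\lim_{m\to\infty}\big(\exp(tX/m)\exp(tY/m)\big)^m.
\]
The usual statement of this formula gives uniform convergence on compact sets.
Applying it to the induced flows on the bundles of $r$-jets of local charts
gives $C^r$ convergence for every $r$. Finally, for $X,Y\in\fk$,
\[
[X,Y]=\lim_{t\to0}t^{-1}\big(\exp(tX)^*Y-Y\big)\in\fk. \qedhere
\]
\end{proof}

\begin{construction}
\label{denseconstruction}
Cover $M$ by finitely many standard balls $B_i$. Using Lemmas \ref{locallemma}
and \ref{polynomiallemma}, choose
\begin{enumerate}
\item for each $i$, finitely many elements of $\fg$ which agree on $B_i$ with a
set of generators of $\fp$;
\item finitely many elements $Y_j\in\fg$ with no common zero, each supported in
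one of the $B_i$.
\end{enumerate}
Let $E\subset\cG$ be the finite set of all $\exp(X)$ and $\exp(\sqrt2X)$, where
$X$ runs through the fields in (1) and (2).
\end{construction}

\begin{proposition}
\label{denseprop}
The set $E$ generates a dense subgroup of $\cG$.
\end{proposition}

\begin{proof}
Let $K$ be the closure of this subgroup, and let $\fk$ be as in Lemma
\ref{trotterlemma}. Since $\ZZ+\sqrt2\,\ZZ$ is dense in $\RR$, all the chosen
fields lie in $\fk$.

Suppose $V\in\fk$ is supported in $B_i$, and let $Z\in\fg$. Every element of
$\fp$ agrees on $B_i$ with an element of $\fk$. So by Lemma \ref{locallemma},
(3), there are $Z_m\in\fk$ converging to $Z$ on $B_i$. The brackets $[Z_m,V]$
are supported in $\supp V$, so they converge to $[Z,V]$ on all of $M$. Thus
$[Z,V]$ is again an element of $\fk$ supported in $B_i$. Applying this twice,
\begin{equation}
\label{idealeq}
[W,[Z,Y_j]]\in\fk\quad\text{for all $j$ and all $W,Z\in\fg$.}
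\end{equation}

Now let $x\in M$. Choose $j$ with $Y_j(x)\ne0$, and write $\psi_t$ for the flow
of $Y_j$. For some $t>0$, the map $\psi_t$ displaces an open neighborhood $O_x$
of $x$. Let $V,W\in\fg$ be supported in $O_x$, and set
\[
Z=\int_0^t(\psi_r)_*V\,dr\in\fg.
\]
As $\frac{d}{dr}(\psi_r)_*V=[(\psi_r)_*V,Y_j]$, we have
$[Z,Y_j]=(\psi_t)_*V-V$. The fields $(\psi_t)_*V$ and $W$ have disjoint
supports. So \eqref{idealeq} gives $[W,V]\in\fk$.

Choose an open cover of $M$ so fine that the union of any two members which meet
lies in some $O_x$. By Lemma \ref{locallemma}, (1), the bracket of two arbitrary
elements of $\fg$ is a sum of brackets of elements supported in members of this
cover. Each term either vanishes or lies in $\fk$ by the previous paragraph.
Hence $[\fg,\fg]\subseteq\fk$.

The space $[\fg,\fg]$ is non-zero and $\cG$-invariant, so the flows of its
elements generate a non-trivial normal subgroup of $\cG$. This subgroup lies in
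$K$. By Theorem \ref{classicaltheorem}, (1), $K=\cG$.
\end{proof}

In the topological case one can use infinite products instead. The following
device is taken from Calegari and Freedman \cite{CF06}, and goes back to
\cite{A58}.

\begin{proposition}
\label{topologicalprop}
Every countable subset of $\Homeo_0(M)$ lies in a finitely generated subgroup.
In particular, $\Homeo_0(M)$ has a finitely generated dense subgroup.
\end{proposition}

\begin{proof}
Cover $M$ by the interiors of finitely many closed balls, each in a chart
homeomorphic to $\RR^n$. By Theorem \ref{classicaltheorem}, (2), it is enough to
treat a sequence $f_0,f_1,\ldots$ supported in one closed ball $B\subset\RR^n$.
Note that compactly supported homeomorphisms of the chart lie in $\Homeo_0(M)$
by Alexander's trick.

Choose a compactly supported homeomorphism $u$ of $\RR^n$ such that the sets
$u^jB$, $j\ge0$, are disjoint and converge to a point. For instance, cut off a
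contracting homothety whose center is far from $B$. Let $B'$ be a closed ball
containing $B$ and $\supp u$, and choose $v$ in the same way for $B'$. Then
\[
\Phi_k=\prod_{j\ge0}u^jf_ku^{-j},\qquad \Psi=\prod_{k\ge0}v^k\Phi_kv^{-k}
\]
are compactly supported homeomorphisms, since in each product the supports are
disjoint and their diameters tend to zero. The element $v^{-k}\Psi v^k$ is the
product of $\Phi_k$ and a homeomorphism which fixes $B'$ pointwise. Hence
\[
[v^{-k}\Psi v^k,u]=\Phi_k\cdot u\Phi_k^{-1}u^{-1}=f_k,
\]
and all $f_k$ lie in $\langle u,v,\Psi\rangle$. The last statement follows
because $\Homeo_0(M)$ is separable.
\end{proof}

We arrive at our main result.

\begin{theorem}
\label{maintheorem}
Let $M$ be a closed manifold and $\cG$ one of the classical groups of Definition
\ref{classicaldef}. Every finite subset $F\subset\cG$ is contained in a subgroup
$\Gamma\subset\cG$ which is finitely generated, simple and dense. In case
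\textup{(T)} the same holds for every countable subset $F$.
\end{theorem}

\begin{proof}
The last statement reduces to the first by Proposition \ref{topologicalprop}.
Fix a metric on $M$. By Theorem \ref{classicaltheorem}, (1) and Remark
\ref{basicremark}, the hypotheses of Theorem \ref{criterion} hold. Let $\delta$
be the resulting constant.

Since $\cG$ is simple and non-abelian, it is perfect. So there is a finite set
$E_0\subset\cG$ such that each element of $F$ is a product of commutators of
elements of $E_0$. By Propositions \ref{denseprop} and \ref{topologicalprop}
there is a finite set $E$ which generates a dense subgroup. Using Theorem
\ref{classicaltheorem}, (2), write each element of $E_0\cup E$ as a product of
elements of $\cG$ whose supports have diameter less than $\delta$. Let $G$ be the
group generated by the finitely many factors which occur, and put $\Gamma=G'$.

Then $\Gamma$ contains $F$. The group $G$ is dense in $\cG$, and in particular
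dense for the uniform topology. So $\Gamma$ is finitely generated and simple by
Theorem \ref{criterion}. Finally, the closure of $\Gamma$ for the topology of
Definition \ref{classicaldef} is non-trivial and is normalized by $G$, hence by
$\cG$. Thus it is all of $\cG$.
\end{proof}

\begin{remark}
In the smooth cases there is no analogue for compactly supported
diffeomorphisms of an open manifold. By Thurston's stability theorem
\cite{T74b}, every non-trivial finitely generated group of these surjects onto
$\ZZ$. The restriction $n\ge2$ in case (S) is also necessary, since a
diffeomorphism of the circle preserving a volume form is conjugate to a rotation
by a conjugacy depending only on the form.
\end{remark}

\section{Examples, and the failure of the theorems of Malcev and Selberg}
\label{examplessection}

\begin{corollary}
\label{actioncor}
Every closed manifold $M$ admits a faithful minimal action of an infinite,
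finitely generated simple group. If $M$ is smooth, the action can be chosen
smooth. If $M$ has a volume form and $\dim M\ge2$, or if $M$ has a symplectic
form, the action can in addition be chosen to preserve this form and to be
ergodic.
\end{corollary}

\begin{proof}
Take $\Gamma$ as in Theorem \ref{maintheorem}. Since $\cG$ is transitive and
$\Gamma$ is dense, every orbit of $\Gamma$ is dense. In particular $\Gamma$ is
infinite. In cases (S) and (H), the representation of $\cG$ on $L^2(M)$ is
strongly continuous, so a $\Gamma$-invariant function is $\cG$-invariant. By
Lemma \ref{locallemma}, (2), its distributional partial derivatives vanish on
every standard ball. Hence it is constant.
\end{proof}

In particular, the fixed point hypothesis in the theorem of \cite{FS08} cannot
be dropped on any closed oriented manifold of dimension at least two.

Recall that by Selberg's lemma, a finitely generated linear group in
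characteristic zero has a torsion-free subgroup of finite index.

\begin{corollary}
Every classical group $\cG$ has a finitely generated subgroup which is not
residually finite. If $\cG$ has a non-trivial element of finite order, then it
has a finitely generated subgroup with no torsion-free subgroup of finite index.
Both statements apply to $\Ham(S^2)$.
\end{corollary}

\begin{proof}
An infinite simple group has no proper subgroup of finite index. For the second
statement, put an element of finite order in $F$. On the sphere one can take a
rotation.
\end{proof}

\begin{example}
The freedom to choose $F$ transfers other features of $\cG$ to $\Gamma$. Let
$\Sigma$ be a closed surface with an area form. By \cite{GG04} there is a
non-zero homogeneous quasimorphism $\varphi$ on $\Ham(\Sigma)$. If $F$ contains
an element $f$ with $\varphi(f)\ne0$, then the commutator length of $f^k$ in
$\Gamma$ tends to infinity with $k$. Thus $\Ham(\Sigma)$ contains finitely
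generated simple groups of infinite commutator width.
\end{example}

Finally, we check that these groups are plentiful.

\begin{theorem}
Every smooth classical group contains continuum many pairwise non-isomorphic
dense, finitely generated simple subgroups.
\end{theorem}

\begin{proof}
If $n\ge2$, fix a standard ball $B$. The infinitesimal rotation in the
$(x_1,x_2)$-plane, or in the $(p_1,q_1)$-plane, belongs to $\fp$. So by Lemma
\ref{locallemma}, (2), there is a flow $R_\theta$ in $\cG$ which acts on $B$ as
rotation through the angle $\theta$. If $n=1$, let $R_\theta$ be the rotations of
$B=M=S^1$. By Remark \ref{basicremark} there are non-commuting $a,b\in\cG$
supported in a compact subset of $B$ which is displaced by $R_\pi$. The element
\[
c(\theta)=[a,R_\theta bR_\theta^{-1}]
\]
depends only on $\theta$ modulo $2\pi$. It is non-trivial for $\theta$ near $0$
and trivial for $\theta$ near $\pi$.

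For three elements $x,y,r$ of any group, put
\[
\Lambda(x,y,r)=\{k\in\ZZ\,|\,[x,r^kyr^{-k}]=1\}.
\]
Suppose $\pi,\theta,\theta'$ are linearly independent over $\QQ$. By Kronecker's
theorem there is a $k$ such that, modulo $2\pi$, $k\theta$ is near $0$ and
$k\theta'$ is near $\pi$. So $\Lambda(a,b,R_\theta)\ne\Lambda(a,b,R_{\theta'})$.
Thus there are continuum many different sets $\Lambda(a,b,R_\theta)$.

Let $\Gamma_\theta$ be given by Theorem \ref{maintheorem} with
$F=\{a,b,R_\theta\}$. A countable group gives rise to only countably many sets
$\Lambda(x,y,r)$, and isomorphic groups give rise to the same ones. Hence the
groups $\Gamma_\theta$ fall into continuum many isomorphism classes.
\end{proof}

\begin{remark}
It follows that most of these groups are not finitely presented. We do not know
whether an infinite, finitely presented simple group can act non-trivially by
volume-preserving diffeomorphisms of a closed manifold. Our method also says
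nothing about real analytic actions, where there are no non-trivial elements of
small support.
\end{remark}

\begin{thebibliography}{KMM15}

\bibitem[AS22]{AS22} A.~Agrachev and A.~Sarychev, \emph{Control on the manifolds
of mappings with a view to the deep learning}, J. Dyn. Control Syst.
\textbf{28} (2022), 989--1008.

\bibitem[A58]{A58} R.~D.~Anderson, \emph{The algebraic simplicity of certain
groups of homeomorphisms}, Amer. J. Math. \textbf{80} (1958), 955--963.

\bibitem[B78]{B78} A.~Banyaga, \emph{Sur la structure du groupe des
diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math.
Helv. \textbf{53} (1978), 174--227.

\bibitem[B97]{B97} A.~Banyaga, \emph{The structure of classical diffeomorphism
groups}, Kluwer, Dordrecht, 1997.

\bibitem[BNS87]{BNS87} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric
invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

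\bibitem[CF06]{CF06} D.~Calegari and M.~Freedman, \emph{Distortion in
transformation groups}, with an appendix by Y.~de Cornulier, Geom. Topol.
\textbf{10} (2006), 267--293.

\bibitem[CLT20]{CLT20} C.~Cuchiero, M.~Larsson and J.~Teichmann, \emph{Deep
neural networks, generic universal interpolation, and controlled ODEs}, SIAM J.
Math. Data Sci. \textbf{2} (2020), 901--919.

\bibitem[EK71]{EK71} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces
of imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

\bibitem[E70]{E70} D.~B.~A.~Epstein, \emph{The simplicity of certain groups of
homeomorphisms}, Compositio Math. \textbf{22} (1970), 165--173.

\bibitem[F11]{F11} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer
program}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011,
72--157.

\bibitem[FS08]{FS08} D.~Fisher and L.~Silberman, \emph{Groups not acting on
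manifolds}, Int. Math. Res. Not. (2008), no.~16.

\bibitem[F60]{F60} G.~M.~Fisher, \emph{On the group of all homeomorphisms of a
manifold}, Trans. Amer. Math. Soc. \textbf{97} (1960), 193--212.

\bibitem[FH06]{FH06} J.~Franks and M.~Handel, \emph{Distortion elements in group
actions on surfaces}, Duke Math. J. \textbf{131} (2006), 441--468.

\bibitem[GG04]{GG04} J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and
diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{24} (2004),
1591--1617.

\bibitem[GS87]{GS87} \'E.~Ghys and V.~Sergiescu, \emph{Sur un groupe remarquable
de diff\'eomorphismes du cercle}, Comment. Math. Helv. \textbf{62} (1987),
185--239.

\bibitem[H54]{H54} G.~Higman, \emph{On infinite simple permutation groups}, Publ.
Math. Debrecen \textbf{3} (1954), 221--226.

\bibitem[HKR20]{HKR20} S.~Hurtado, A.~Kocsard and F.~Rodr\'iguez-Hertz, \emph{The
Burnside problem for $\Diff_\omega(S^2)$}, Duke Math. J. \textbf{169} (2020),
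3261--3290.

\bibitem[HL19]{HL19} J.~Hyde and Y.~Lodha, \emph{Finitely generated infinite
simple groups of homeomorphisms of the real line}, Invent. Math. \textbf{218}
(2019), 83--112.

\bibitem[HLR23]{HLR23} J.~Hyde, Y.~Lodha and C.~Rivas, \emph{Two new families of
finitely generated simple groups of homeomorphisms of the real line}, J. Algebra
\textbf{635} (2023), 1--22.

\bibitem[KKL19]{KKL19} S.-h.~Kim, T.~Koberda and Y.~Lodha, \emph{Chain groups of
homeomorphisms of the interval}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{52}
(2019), 797--820.

\bibitem[KMM15]{KMM15} N.~Koban, J.~McCammond and J.~Meier, \emph{The
BNS-invariant for the pure braid groups}, Groups Geom. Dyn. \textbf{9} (2015),
665--682.

\bibitem[MT20]{MT20} N.~Matte Bon and M.~Triestino, \emph{Groups of piecewise
linear homeomorphisms of flows}, Compos. Math. \textbf{156} (2020), 1595--1622.

\bibitem[M06]{M06} H.~Matui, \emph{Some remarks on topological full groups of
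Cantor minimal systems}, Internat. J. Math. \textbf{17} (2006), 231--251.

\bibitem[MV95]{MV95} J.~Meier and L.~VanWyk, \emph{The Bieri--Neumann--Strebel
invariants for graph groups}, Proc. London Math. Soc. (3) \textbf{71} (1995),
263--280.

\bibitem[P02]{P02} L.~Polterovich, \emph{Growth of maps, distortion in groups and
symplectic geometry}, Invent. Math. \textbf{150} (2002), 655--686.

\bibitem[R10]{R10} T.~Rybicki, \emph{Commutators of contactomorphisms}, Adv.
Math. \textbf{225} (2010), 3291--3326.

\bibitem[SP54]{SP54} M.~E.~Shanks and L.~E.~Pursell, \emph{The Lie algebra of a
smooth manifold}, Proc. Amer. Math. Soc. \textbf{5} (1954), 468--472.

\bibitem[S12]{S12} R.~Strebel, \emph{Notes on the Sigma invariants},
arXiv:1204.0214.

\bibitem[T74a]{T74a} W.~Thurston, \emph{Foliations and groups of
diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem[T74b]{T74b} W.~Thurston, \emph{A generalization of the Reeb stability
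theorem}, Topology \textbf{13} (1974), 347--352.

\end{thebibliography}

\end{document}
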